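\documentclass[reqno,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=430pt,textheight=630pt]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sa}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\ad}{ad}
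\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\begin{center}
{\LARGE\bf Ground states of curved Yang-Mills gauge theories}\\[0.3cm]
{\bf Minimizing connections over non-orientable four-manifolds\\
and a topological formula for the mass of an instanton}\\[0.4cm]
Claude. Autonomous unpublished manuscript\\[0.6cm]
\textbf{Abstract}\footnote{We write \textbf{LGB} for Lie group bundle and \textbf{LAB} for Lie algebra bundle.}
\end{center}

\begin{quote}
We prove that the Yang-Mills action over a closed non-orientable four-manifold $M$ attains its infimum on every bundle which has no flat connection over the complement of a point. The Riemannian metric is arbitrary. The structure may be any compact Lie group with simple Lie algebra $\g$, or a bundle of such groups as in Fischer's curved Yang-Mills gauge theory. On the remaining non-flat bundles the only possible failure is a single instanton shrinking on a flat background. We compute the leading term of its action, a non-local mass, and show that the integral of this mass is topological: it equals $\frac12\chi(M)\dim\g+h^1-h^0$, where the $h^j$ are the twisted Betti numbers of the background. In particular, if $\chi(M)+2b_1(M)<2$, then every principal bundle with compact simply connected structure group carries a minimizer, for every metric. An $\mathrm{SO}(3)$-bundle over the round $\RP^4$ shows that exceptions do occur.
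\end{quote}

\tableofcontents

\section{Introduction and summary}

Curved Yang-Mills gauge theory was formulated infinitesimally by Kotov and Strobl \cite{KS} and integrated by Fischer \cite{Fischer}. Its data are:
\begin{itemize}
\item a manifold $M$ with a metric, here closed, connected, Riemannian and four-dimensional;
\item an LGB $\G\to M$ in place of the structure group, here with compact fibres whose Lie algebra $\g$ is simple;
\item a multiplicative Yang-Mills connection on $\G$, which induces a connection $\nabla^\G$ on the LAB of $\G$ with curvature $\ad_\zeta$ for a 2-form $\zeta$;
\item an invariant fibre metric $\kappa$, here a constant multiple of the Killing form;
\item a principal $\G$-bundle $\PP$.
\end{itemize}
In a local gauge $s$ of $\PP$, a connection $A$ has the field strength
$F_s=\dd^{\nabla^\G}A_s+\frac12[A_s\wedge A_s]+\zeta$. Its action is
\[
\Sa(A)=\int_M|F|^2 ,
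\]
for which no orientation is needed. A trivial LGB gives back ordinary Yang-Mills theory.

The paper \cite{Fischer} constructs the Lagrangian and exhibits theories which no field redefinition can flatten. We take up the next question: \emph{do the field equations have solutions, and is there one of least action?} We call a smooth connection on $\PP$ which minimizes $\Sa$ a \textbf{ground state}.

This is an old problem already for trivial LGBs. The action is conformally invariant, so a minimizing sequence may concentrate at points. Sedlacek \cite{Sedlacek} showed that it still has a smooth Yang-Mills limit, but the limit may live on another bundle. Over oriented manifolds this cannot be avoided: the $\mathrm{SU}(2)$-bundle of charge one over a flat torus has no ground state \cite{BvB}. Taubes \cite{Taubes82,Taubes84b} obtained ground states there as instantons, under conditions on the intersection form or for large charge.

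A non-orientable manifold has neither a self-duality equation nor a Chern-Weil lower bound for the action. We show that the minimization problem is nevertheless solvable there for \emph{every} metric, outside a class of exceptions restricted by topology alone. The basic hypothesis is a version of the property singled out in \cite{Fischer}: the theory cannot be flattened.

\begin{remark}[Earlier work and borrowed ideas]
The closest result known to us is due to Yin \cite{Yin}. For $\mathrm{SO}(3)$-bundles in the oriented setting he used test connections to show, under certain assumptions, that minimization either succeeds or produces an (anti-)self-dual connection. The strict inequality of Proposition~\ref{prop:attract} goes back to Taubes \cite{Taubes84a}; see also \cite{IM,MR}. We reprove it because we need it for all $\g$. That the instanton number is only defined modulo two on a non-orientable manifold is well known, see e.g.\ \cite{TY}.

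To our knowledge the existence theorem, the mass and the formula for its integral are new. The mass plays the role which the constant term of the Green's function plays in Schoen's solution of the Yamabe problem \cite{Schoen}. Its harmonic part is the gluing obstruction of \cite{Taubes84b,Donaldson}. Our computation of its integral is modelled on \cite{MS,AB}, and the local correction of the instanton follows \cite{Taubes82}.
\end{remark}

\subsection{Summary}

Let $M$ be non-orientable, and scale $\kappa$ so that the basic instanton has action $1$. By Proposition~\ref{prop:reduction} the problem only depends on the adjoint LAB $V=\ad(\PP)$. Inserting an instanton at a point turns $V$ into an LAB $V'$, its \textbf{twin}. An anti-instanton gives the same result, and $V''\cong V$. For a flat connection $\theta$ we denote by $h^j(\theta)$ the dimension of the $j$-th cohomology of $M$ with coefficients in the corresponding flat LAB. Our main result is Theorem~\ref{thm:main}.

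\begin{theorem*}[Existence of ground states]
For every Riemannian metric, $\PP$ has a ground state unless all of the following hold:
\begin{enumerate}
\item $V'$ admits a flat connection and $V$ does not;
\item the infimum of the action is exactly $1$;
\item every flat connection $\theta$ on $V'$ satisfies $\frac12\chi(M)\dim\g+h^1(\theta)-h^0(\theta)\geq0$.
\end{enumerate}
\end{theorem*}

The reason for (1) is that a small instanton is attracted by curvature of the opposite duality. On a non-orientable manifold we may choose the duality of the instanton freely, so \emph{any} non-zero curvature attracts it.

A flat background exerts no such force, and we have to go to the next order. There an instanton of size $\lambda$ has action $1+4\pi^4m\lambda^4$ up to smaller terms. The \textbf{mass} $m$ depends on the position and the gauge orientation of the instanton and on the global geometry of $M$. It is a matrix element of an endomorphism $K(\tilde x,\tilde x)$, defined on the orientation cover $\tM$. Although it cannot be computed pointwise in general, Theorem~\ref{thm:mass} gives its integral.

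\begin{theorem*}[The total mass is topological]
For every metric and every flat connection $\theta$,
\[
\int_{\tM}\tr K(\tilde x,\tilde x)=\tfrac12\chi(M)\dim\g+h^1(\theta)-h^0(\theta).
\]
\end{theorem*}

This yields (3). Corollaries~\ref{cor:curved} and~\ref{cor:classical} give two situations in which all bundles have ground states.

\begin{corollary*}[Ground states on all bundles]
For every metric on $M$ we have:
\begin{itemize}
\item If $\G$ has simply connected fibres and cannot be flattened over the complement of a point, then every principal $\G$-bundle has a ground state.
\item If $\chi(M)+2b_1(M)<2$, then every ordinary principal bundle with compact simply connected structure group has a ground state.
\end{itemize}
\end{corollary*}

For instance, the non-trivial $\mathrm{SU}(2)$-bundle over $\RP^2\times\RP^2$ carries, for every metric, a non-flat Yang-Mills connection with less action than one instanton.

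\subsection{Conclusion}

The impossibility of flattening a theory thus has a dynamical consequence: over a non-orientable manifold it forces ground states to exist. The theorem does not decide every case. Condition (3) is only shown to be necessary for failure, and Example~\ref{ex:RP4} shows that failure occurs. We also do not decide whether a bundle without ground state carries other critical points.

\subsection{Notation and conventions}

\begin{itemize}
\item Unless stated otherwise, $M$ is a closed connected non-orientable four-manifold with Riemannian metric $g$. Rescaling $g$ does not change $\Sa$, so we assume that the injectivity radius exceeds $1$. Simply connected groups are understood to be connected.
\item All LABs have fibre $\g$, and their connections preserve the bracket. Every derivation of $\g$ is inner, so the connections on an LAB $W$ form an affine space over $\Omega^1(M;W)$, and curvatures $F_A$ lie in $\Omega^2(M;W)$. We put
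\[
E(W)=\inf\{\Sa(A): A\text{ a smooth connection on }W\}.
\]
By approximation, Lipschitz connections give the same infimum. We call $W$ \textbf{flat} if it admits a flat connection.
\item The group $\pi_3(\Aut\g)\cong\Z$ is generated by the homomorphism from $\mathrm{SU}(2)$ belonging to a long root \cite[\S8]{AHS}. We scale $\kappa>0$ so that $\int_{\Sph^4}\kappa(F\wedge F)=\pm k$ on the bundle with clutching function of degree $k$.
\item Where an orientation is chosen, $P^+\omega=\omega^+$ is the self-dual part of a 2-form and $\dd^+=P^+\dd$. We have $\kappa(F\wedge F)=(|F^+|^2-|F^-|^2)\,\mathrm{vol}$.
\item $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2$. Constants $C$ and symbols $O$ do not depend on the small parameters $\lambda,\rho,\varepsilon$, except as shown by a subscript.
\end{itemize}

\subsection{Assumed background}

We use the basic theory of instantons as in \cite{DK}, Hodge theory with coefficients in a flat orthogonal bundle, and the heat kernel on a closed manifold. The facts needed from \cite{Fischer} and the compactness theorems are stated in Section~\ref{sec:basics}.

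\section{Needed basics}\label{sec:basics}

The arguments of this section are standard. The experienced reader may note Proposition~\ref{prop:direct} and continue with Section~\ref{sec:insert}.

\subsection{From principal LGB-bundles to LABs}

We use the following from \cite[\S3]{Fischer}. The connection $\nabla^\G$ preserves the bracket, and connections on $\PP$ exist. If $s'=s\cdot\sigma$ are two local gauges and $\Delta\sigma$ is the Darboux derivative, then
\begin{equation}\label{eq:fischer}
A_{s'}=\Ad_{\sigma^{-1}}A_s+\Delta\sigma,\qquad
\Ad_{\sigma^{-1}}\circ\nabla^\G\circ\Ad_\sigma=\nabla^\G+\ad_{\Delta\sigma}.
\end{equation}
Let $\ad(\PP)$ be the LAB associated to $\PP$ by the adjoint representation of $\G$. Each gauge identifies it locally with the LAB of $\G$, and two such identifications differ by $\Ad_\sigma$.

\begin{proposition}[Reduction to the adjoint LAB]\label{prop:reduction}
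There is an action-preserving affine bijection between the connections on $\PP$ and the connections on $\ad(\PP)$.
\end{proposition}

\begin{proof}
By \eqref{eq:fischer} the local connections $\nabla^\G+\ad_{A_s}$ glue to a connection on $\ad(\PP)$. Its curvature is $\ad_{F_s}$, because $\nabla^\G$ has curvature $\ad_\zeta$. The connections on $\PP$ form an affine space over the horizontal equivariant 1-forms, that is, over $\Omega^1(M;\ad(\PP))$. Our map is affine, and its linear part is the identity.
\end{proof}

\subsection{Twins}

Let $W$ be an LAB and $B\subset M$ an oriented closed ball. Trivialize $W$ over $B$, cut along $\partial B$, and reglue with a map $\partial B\to\Aut\g$ of degree $k$. We denote the result by $W\#_Bk$. It does not depend on the trivialization, since automorphisms of $\g$ preserve $\kappa$ and therefore the degree.

\begin{definition}[Twin]
The \textbf{twin} of $W$ is $W'=W\#_B1$.
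\end{definition}

\begin{lemma}[Only the parity matters]\label{lem:twin}
Up to isomorphism, $W'$ depends neither on $B$ nor on its orientation, and $W''\cong W$. An LAB obtained from $W$ by regluing in finitely many disjoint balls is isomorphic to $W$ or to $W'$.
\end{lemma}

\begin{proof}
As $M$ is connected and non-orientable, any two oriented balls are ambiently isotopic. Hence $W\#k=W\#_Bk$ is independent of the oriented ball. Reversing the orientation gives $W\#k\cong W\#(-k)$. We also have $(W\#k)\#l\cong W\#(k+l)$, and so
\[
W\#(k+2)\cong\bigl(W\#(k+1)\bigr)\#1\cong\bigl(W\#(k+1)\bigr)\#(-1)\cong W\#k .\qedhere
\]
\end{proof}

\begin{remark}[Relative Chern-Weil formula]\label{rem:CW}
Suppose that two LABs with connections over an oriented ball $B$ are identified near $\partial B$ by a map of degree $k$ which matches the connections. Gluing them to a bundle over $\Sph^4$ shows that their integrals $\int_B\kappa(F\wedge F)$ differ by $\pm k$. The difference depends only on the gluing map.
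\end{remark}

\subsection{The direct method}

\begin{theorem}[Yang-Mills flow and compactness]\label{thm:cited}
\leavevmode

\noindent{\upshape\footnotesize\cite{Struwe}, \cite[Thm.~1.1, Cor.~1.2]{WaldronLong}, \cite[Thms.~1.1, 1.3]{WaldronComp}, \cite{Uhlenbeck}}

\noindent Let $V$ be an LAB over a closed Riemannian four-manifold $M$.
\begin{enumerate}
\item For smooth initial data, the flow $\partial_tA=-\dd_A^*F_A$ has a smooth solution for all $t\geq0$.
\item Let $A_i(t)$, $0\le t<1$, be solutions of uniformly bounded action with $\int_0^1\|\dd_{A_i}^*F_{A_i}\|^2\dd t\to0$. After passing to a subsequence, there are a finite set $\Sigma$, an LAB $W$ over $M\setminus\Sigma$ with a Yang-Mills connection $A_\infty$, and isomorphisms $u_i\colon V\to W$ over open sets exhausting $M\setminus\Sigma$, such that $u_i(A_i(\frac12))\to A_\infty$ in $C^\infty_{\mathrm{loc}}$.
\item $W$ and $A_\infty$ extend smoothly over $\Sigma$.
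\end{enumerate}
\end{theorem}

The cited results on the flow need no orientation. They are phrased for vector bundles, but the bracket passes to the limit. Indeed, the brackets transported by orthogonal $u_i$ are bounded and parallel for converging connections. A subsequence therefore converges smoothly, fibrewise within the compact $\mathrm{O}(\g)$-orbit of the bracket of $\g$. Correcting $u_i$ by orthogonal maps tending to the identity makes them LAB isomorphisms.

\begin{proposition}[Changing the bundle costs one instanton]\label{prop:direct}
If $E(V)$ is not attained, then there is a smooth connection $A_\infty$ on $V'$ with $\Sa(A_\infty)+1\le E(V)$.
\end{proposition}

\begin{proof}
Start the flow at the members of a minimizing sequence. The action decreases at the rate $2\|\dd_A^*F_A\|^2$ and stays above $E(V)$, so Theorem~\ref{thm:cited} applies. The connections $A_i=A_i(\frac12)$ still form a minimizing sequence, and $\Sa(A_\infty)\le E(V)$ by Fatou's lemma. Since $E(V)$ is not attained, $W\not\cong V$.

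Let $B_j$ be disjoint oriented balls of radius $\rho$ around the points of $\Sigma$. For large $i$, the map $u_i$ exhibits $W$ as a regluing of $V$ in these balls. So $W\cong V'$ by Lemma~\ref{lem:twin}, and the degree is non-zero for at least one $j$, which may depend on $i$. Near $\partial B_j$ we have $u_i(A_i)\to A_\infty$ smoothly. Interpolating there with a cut-off function and using Remark~\ref{rem:CW}, we get
\[
\int_{B_j}|F_{A_i}|^2\geq\Bigl|\int_{B_j}\kappa(F_{A_i}\wedge F_{A_i})\Bigr|\geq1-\int_{B_j}|F_{A_\infty}|^2-o(1).
\]
Adding the action outside the balls gives
$E(V)\geq\Sa(A_\infty)+1-2\sum_j\int_{B_j}|F_{A_\infty}|^2$. Now let $\rho\to0$.
\end{proof}

\section{Inserting an instanton}\label{sec:insert}

\subsection{Dipoles}

\begin{definition}[Dipole]
Let $W$ be an LAB and $x\in M$. A \textbf{dipole} at $x$ is an element
\[
\mu=\tfrac12\,\iota(\dd\bar y\wedge\dd y)\in\Lambda^2\mathrm{T}_x^*M\otimes W_x ,
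\]
where $y\colon\mathrm{T}_xM\to\mathbb{H}$ is a linear isometry and $\iota\colon\mathrm{Im}\,\mathbb{H}\to W_x$ is a Lie algebra isomorphism onto the $\mathfrak{su}(2)$ of a long root. We orient $\mathrm{T}_xM$ so that $\mu$ is self-dual.
\end{definition}

Both orientations occur, since we may compose $y$ with a reflection.

\begin{lemma}[Averaging over dipoles]\label{lem:average}
Fix an orientation at $x$.
\begin{enumerate}
\item If $0\neq\omega\in\Lambda^+_x\otimes W_x$, then $\langle\omega,\mu\rangle>0$ for some self-dual dipole $\mu$.
\item If $L$ is a symmetric endomorphism of $\Lambda^+_x\otimes W_x$ with $\tr L<0$, then $\langle\mu,L\mu\rangle<0$ for some self-dual dipole $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The compact group $\mathrm{SO}(\mathrm{T}_xM)\times\Aut(W_x)$ preserves the set of self-dual dipoles. It acts irreducibly on $\Lambda^+_x\otimes W_x$, as both factors are absolutely irreducible. By Schur's lemma, the mean of $\mu$ over an orbit is zero, and the mean of $\langle\mu,L\mu\rangle$ is $|\mu|^2\tr L/(3\dim\g)$. This gives (2). It also shows that $\langle\omega,\mu\rangle$ has mean zero and positive mean square, which gives (1).
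\end{proof}

Fix a dipole $\mu$. We use $y$ as normal coordinates on the oriented geodesic ball $B$ of radius $1$ around $x$, and a trivialization $W|_B\cong B\times W_x$. Let $r=|y|$. The Euclidean metric $g_0$ has its own self-dual projection $P_0^+$, and $|P^+-P_0^+|\le Cr^2$. Put $q=y/r$ and, for $0<\lambda<\frac12$,
\[
\Theta=\iota(q^{-1}\dd q)=r^{-1}\,\partial_r\lrcorner\,\mu,\qquad
I=I_\lambda=\frac{\lambda^2}{\lambda^2+r^2}\,\Theta,\qquad
\beta=r^{-2}\,\Theta .
\]
This is the basic instanton in singular gauge, and $\lambda^2\beta$ is its tail. Write $\mu_N=\dd r\wedge\partial_r\lrcorner\,\mu$. From $\dd(r\partial_r\lrcorner\,\mu)=2\mu$ and $\dd\Theta+\frac12[\Theta\wedge\Theta]=0$ we get
\begin{equation}\label{eq:curv}
F_I=\frac{2\lambda^2}{(\lambda^2+r^2)^2}\,(\mu-2\mu_N),\qquad
\dd\beta=\frac{2}{r^4}\,(\mu-2\mu_N).
\end{equation}
The form $\mu-2\mu_N$ is the image of $\mu$ under a reflection. So both forms in \eqref{eq:curv} are anti-self-dual for $g_0$, and
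\begin{equation}\label{eq:bounds}
r|I|+|F_I^+|\le\frac{C\lambda^2}{\lambda^2+r^2}\le\frac{C\lambda}{r}.
\end{equation}
For a constant form $\omega\in\Lambda_x^+\otimes W_x$, Stokes' theorem gives
\begin{equation}\label{eq:flux}
\int_{r=t}\kappa(\omega\wedge\beta)=t^{-4}\int_{r\le t}2\,\kappa(\omega\wedge\mu)=\pi^2\langle\omega,\mu\rangle .
\end{equation}
The gauge transformation induced by $q^{-1}$ turns $I$ into $-\iota(\mathrm{Im}(\dd y\,\bar y))/(\lambda^2+r^2)$, which is smooth at $x$. We call this the \textbf{regular gauge}. It extends $W|_{M\setminus\{x\}}$ to the twin $W'$.

\begin{lemma}[The action after insertion]\label{lem:glue}
Let $A$ be a smooth connection on $W$, equal to $\dd+a$ over $B$ with $a(x)=0$. Let $c$ be a 1-form on $B\setminus\{x\}$ which vanishes near $\partial B$ and is such that $\dd+c$ is smooth at $x$ in the regular gauge. Then $A+c$ is a Lipschitz connection on $W'$, and
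\[
\Sa(A+c)=\Sa(A)+1+2\int_B\bigl(|F^+_{A+c}|^2-|F_A^+|^2\bigr).
\]
\end{lemma}

\begin{proof}
The form $a$ stays Lipschitz in the regular gauge, because $|a|\le Cr$ and $|\dd q|\le C/r$. Over $B$ we have $|F|^2\mathrm{vol}=2|F^+|^2\mathrm{vol}-\kappa(F\wedge F)$. By Remark~\ref{rem:CW}, adding $c$ changes $\int_B\kappa(F\wedge F)$ by $\int_{\R^4}\kappa(F_I\wedge F_I)$. This number is $-1$, since $q$ induces a generator of $\pi_3(\Aut\g)$ and $F_I$ is anti-self-dual.
\end{proof}

We fix radial cut-off functions $\phi_\rho(r)=\phi_1(r/\rho)$, equal to $1$ for $r\le\rho/2$ and to $0$ for $r\geq\rho$.

\subsection{Curved backgrounds attract}

\begin{proposition}[Taubes' inequality]\label{prop:attract}
\leavevmode

\noindent{\upshape\footnotesize Variation of \cite{Taubes84a}}

\noindent If $A$ is a smooth non-flat connection on $W$, then $E(W')<\Sa(A)+1$.
\end{proposition}

\begin{proof}
Choose a point $x$ and an orientation at $x$ with $\omega=F_A^+(x)\neq0$. By Lemma~\ref{lem:average} there is a self-dual dipole with $\langle\omega,\mu\rangle>0$. By Lemma~\ref{lem:twin} the insertion leads to $W'$, whichever orientation was chosen.

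Trivialize $W|_B$ radially, so that $A=\dd+a$ with $a(x)=0$, and put $c=\phi_\rho I$ with $\rho\le\frac12$. Then
\[
F^+_{A+c}-F^+_A=\phi_\rho F_I^++\phi_\rho[a\wedge I]^++(\dd\phi_\rho\wedge I)^++\tfrac12(\phi_\rho^2-\phi_\rho)[I\wedge I]^+ .
\]
By \eqref{eq:bounds} the first two terms are bounded by $C\lambda^2/(\lambda^2+r^2)$, and they vanish for $r\geq\rho$. Their $L^1$-norms are thus $O(\lambda^2\rho^2)$ and their squared $L^2$-norms are $O(\lambda^4|\log\lambda|)$. The last two terms add up to $\lambda^2(\dd\phi_\rho\wedge\beta)^++O_\rho(\lambda^4)$.

The $L^1$-norm of $\dd\phi_\rho\wedge\beta$ is bounded independently of $\rho$, and $F_A^+=\omega+O(\rho)$ on its support. Hence \eqref{eq:flux} gives
\[
\int_B\kappa(F_A^+\wedge\dd\phi_\rho\wedge\beta)=-\pi^2\langle\omega,\mu\rangle+O(\rho).
\]
By Lemma~\ref{lem:glue},
\[
\Sa(A+c)=\Sa(A)+1-4\pi^2\lambda^2\bigl(\langle\omega,\mu\rangle+O(\rho)\bigr)+O_\rho(\lambda^4|\log\lambda|).
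\]
Choose first $\rho$ and then $\lambda$ small.
\end{proof}

\section{The mass of a flat connection}

In this section $\theta$ is a flat connection on an LAB $W$. Exterior derivatives, Hodge Laplacians $\Box$ and the numbers $h^j=h^j(\theta)$ are taken with respect to $\theta$.

\subsection{Definition}

Let $\Pi$ be the orthogonal projection of $L^2(M;\Lambda^2\otimes W)$ onto the exact forms, and put
\[
T=\tfrac12-\Pi .
\]
The kernel of this operator is singular on the diagonal. We will see that the singularity only couples forms of opposite duality.

Let $p\colon\tM\to M$ be the orientation cover. Its deck transformation $\tau$ is an orientation-reversing isometry without fixed points, so $\tau^*$ anticommutes with the Hodge star. Therefore
\[
J\colon L^2(M;\Lambda^2\otimes W)\to L^2(\tM;\Lambda^+\otimes p^*W),\qquad J\omega=(p^*\omega)^+,
\]
is unitary, with $p^*J^{-1}u=u+\tau^*u$, and it intertwines the Hodge Laplacians. We identify an oriented ball $B\subset M$ with its lift of the same orientation. Then $B\cap\tau B=\emptyset$, and $J$ is the identity on self-dual forms supported in $B$.

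\begin{lemma}[The kernel near the diagonal]\label{lem:kernel}
The self-adjoint operator $\widetilde T=JTJ^{-1}$ has the following properties.
\begin{enumerate}
\item Its Schwartz kernel $K$ is smooth away from the graph of $\tau$. In particular $K$ is smooth near the diagonal and on $B\times B$.
\item If $\gamma$ is a distributional 1-form with compact support in the interior of $B$, then $\widetilde T(\dd^+\gamma)$ vanishes on $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widetilde\Pi$ and $H$ be the projections onto the exact and the harmonic 2-forms on $\tM$. The Hodge decomposition reads $1=\widetilde\Pi+*\widetilde\Pi*{}+H$, and $H$ commutes with $*$. For self-dual $u$ this gives $2P^+\widetilde\Pi u=u-Hu$. Since $p^*\Pi=\widetilde\Pi p^*$, we obtain
\begin{equation}\label{eq:T}
\widetilde Tu=\tfrac12u-P^+\widetilde\Pi(u+\tau^*u)=\tfrac12Hu-P^+\widetilde\Pi\tau^*u .
\end{equation}

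$\bullet$ The operator $H$ is smoothing. The operator $\widetilde\Pi$ is pseudo-differential, so its kernel is smooth off the diagonal. This proves (1).

$\bullet$ In $\dd^+\gamma=\frac12(\dd\gamma+*\dd\gamma)$ the first summand is exact and the second is coexact. Hence $H\dd^+\gamma=0$ and $\widetilde\Pi\tau^*\dd^+\gamma=\frac12\tau^*\dd\gamma$. The latter is supported in $\tau B$, which proves (2).
\end{proof}

\begin{definition}[Mass]
A dipole $\mu$ at $x$ determines an orientation, that is, a point $\tilde x\in\tM$ over $x$. Its \textbf{mass} is
\[
m_\theta(\mu)=\langle\mu,K(\tilde x,\tilde x)\mu\rangle .
\]
\end{definition}

\begin{remark}[Repulsion and attraction]
The first term on the right of \eqref{eq:T} is non-negative, and over an oriented manifold it is the only one that contributes. The second term is the interaction of the instanton with its mirror image at $\tau\tilde x$. A negative mass is therefore a purely non-orientable effect.
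\end{remark}

\subsection{The total mass}

\begin{theorem}[The total mass is topological]\label{thm:mass}
We have
\[
\int_{\tM}\tr K(\tilde x,\tilde x)=\tfrac12\chi(M)\dim\g+h^1-h^0 .
\]
If the right hand side is negative, then some dipole has negative mass.
\end{theorem}

\begin{proof}
We compute the limit of $\Tr(Te^{-t\Box})=\Tr(\widetilde Te^{-t\Box})$ as $t\to0$ in two ways.

$\bullet$ By Lemma~\ref{lem:kernel} we can write $K=K_1+K_2$, where $K_1$ is smooth and the distribution $K_2$ vanishes near the diagonal. The contribution of $K_1$ tends to the trace of the operator with kernel $K_1$, which is $\int\tr K(\tilde x,\tilde x)$. The contribution of $K_2$ is its pairing with the heat kernel. It tends to zero, since the heat kernel tends to zero in $C^\infty$ away from the diagonal.

$\bullet$ Let $Z_j(t)$ be the trace of $e^{-t\Box}$ on $\Omega^j(M;W)$. The differential identifies the spectrum on coexact $j$-forms with the spectrum on exact $(j+1)$-forms. The heat trace is therefore $Z_0-h^0$ on exact 1-forms, and $Z_1-h^1-(Z_0-h^0)$ on exact 2-forms. Hence
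\begin{align*}
\Tr(Te^{-t\Box})&=\tfrac12Z_2-Z_1+Z_0+h^1-h^0\\
&=\tfrac12\sum_{j=0}^4(-1)^jZ_j+\tfrac12(Z_0-Z_4)-\tfrac12(Z_1-Z_3)+h^1-h^0 .
\end{align*}
In the alternating sum the non-zero eigenvalues cancel, which leaves $\sum_j(-1)^jh^j=\chi(M)\dim\g$.

Let $\Box_j$ be the Laplacian on $\Omega^j(\tM;p^*W)$. Forms on $M$ are the $\tau$-invariant forms on $\tM$, and the Hodge star maps invariant $(4-j)$-forms onto anti-invariant $j$-forms. So
\[
Z_j=\tfrac12\Tr\bigl((1+\tau^*)e^{-t\Box_j}\bigr),\qquad
Z_{4-j}=\tfrac12\Tr\bigl((1-\tau^*)e^{-t\Box_j}\bigr).
\]
The difference $Z_j-Z_{4-j}=\Tr(\tau^*e^{-t\Box_j})$ is an integral of the heat kernel over the graph of $\tau$. It tends to zero because $\tau$ has no fixed point.

This proves the formula. The last assertion follows from Lemma~\ref{lem:average}(2).
\end{proof}

\subsection{The action of a small instanton}

Cutting off $I$ is not accurate enough here. The curvature of $g$ gives $I$ a self-dual part whose squared norm may have order $\lambda^4|\log\lambda|$, and this would hide the mass. We first remove that error near $x$, and then let the background respond.

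\begin{proposition}[The mass is the leading term]\label{prop:expansion}
Let $\mu$ be a dipole and $\eta>0$. For all sufficiently small $\lambda>0$,
\[
E(W')\le1+\bigl(4\pi^4m_\theta(\mu)+\eta\bigr)\lambda^4 .
\]
In particular $E(W')\le1$, and $E(W')<1$ if some dipole has negative mass.
\end{proposition}

\begin{proof}
We use a $\theta$-parallel trivialization over $B$. Let $\phi=\phi_{1/2}$ and $\psi=\phi_{1/4}$, and let $\lambda<\varepsilon<\frac18$. Thus $\phi=1$ on the support of $\psi$, and $\psi=1$ on the support of $\phi_\varepsilon$.

$\bullet$ \emph{Splitting the error.} On $B\setminus\{x\}$ put
\[
e=\dd^+(\phi\beta),\qquad e_\varepsilon=(1-\phi_\varepsilon)e .
\]
As $\dd\beta$ is anti-self-dual for $g_0$, we have $|e|\le Cr^{-2}$. So $e_\varepsilon$ is smooth and $e_\varepsilon\to e$ in $L^1$. For $r\geq\varepsilon/2$ we have $I=\lambda^2\beta+O_\varepsilon(\lambda^4)$ in $C^1$. Therefore
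\[
F^+_{\phi I}=\phi_\varepsilon F_I^++\lambda^2e_\varepsilon+O_\varepsilon(\lambda^4).
\]
Let $w=P_0^+(\phi_\varepsilon F_I^+)$, which is smooth in the regular gauge. By \eqref{eq:bounds} and $|P^+-P_0^+|\le Cr^2$,
\begin{equation}\label{eq:w}
\|w\|\le C\lambda\varepsilon,\qquad
\|rw\|\le C\lambda^2\varepsilon,\qquad
\|w-\phi_\varepsilon F_I^+\|\le C\lambda^2\varepsilon^2 .
\end{equation}

$\bullet$ \emph{Removing the inner error.} We work on $(\R^4,g_0)$ in the regular gauge, with the covariant derivative $\nabla$ of $I$. The inequalities of Hardy and Kato give $\|u/r\|\le\|\nabla u\|$ for compactly supported self-dual forms $u$. By the Riesz representation theorem in the completion for the norm $\|\nabla u\|$, and by elliptic regularity, there is a smooth self-dual $u$ with
\[
\nabla^*\nabla u=-2w,\qquad\|\nabla u\|\le2\|rw\| .
\]
Since $F_I$ is anti-self-dual, the Weitzenb\"ock formula reads $2P_0^+\dd_I\dd_I^*u=\nabla^*\nabla u$, and $\dd_I^*\dd_I^*u=\pm*[F_I\wedge u]=0$. Thus $\alpha=\dd_I^*u$ satisfies
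\begin{equation}\label{eq:alpha}
P_0^+\dd_I\alpha=-w,\qquad\dd_I^*\alpha=0,\qquad\|\alpha\|\le C\lambda^2\varepsilon .
\end{equation}
For every compactly supported 1-form $\xi$, integration by parts gives
\[
\|\nabla\xi\|^2\le2\|P_0^+\dd_I\xi\|^2+\|\dd_I^*\xi\|^2+C\int|F_I||\xi|^2 .
\]
Put $\gamma=\psi\alpha$. We apply this inequality to $\xi=\gamma$, using $|F_I|\le C\lambda^{-2}$, and to $\xi=r^2\gamma$, using $r^4|F_I|\le C$. With \eqref{eq:w}, \eqref{eq:alpha} and the inequalities of Sobolev and Kato we find
\begin{align*}
\|\gamma\|_{L^4}\le C\|\nabla\gamma\|&\le C\bigl(\|w\|+\lambda^{-1}\|\alpha\|\bigr)\le C\lambda\varepsilon,\\
\|r^2\nabla\gamma\|&\le C\bigl(\|r^2w\|+\|\alpha\|\bigr)\le C\lambda^2\varepsilon .
\end{align*}
Return to the trivialization of $W$ and set $c=\phi I+\gamma$. Then $F_c=F_{\phi I}+\dd_I\gamma+\frac12[\gamma\wedge\gamma]$, and pointwise $|P^+\dd_I\gamma+w|\le C(|\alpha|+r^2|\nabla\gamma|)$. Collecting the estimates,
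\begin{equation}\label{eq:Fc}
\|F_c^+-\lambda^2e_\varepsilon\|\le C\lambda^2\varepsilon+C_\varepsilon\lambda^4 .
\end{equation}

$\bullet$ \emph{The response of the background.} Choose a smooth $b\in\Omega^1(M;W)$, independent of $\lambda$, with
\[
\dd b=-2\Pi e_\varepsilon .
\]
Adding an exact form, we arrange $b(x)=0$. The connection $A=\theta+\lambda^2b$ has $F_A=\lambda^2\dd b+O_\varepsilon(\lambda^4)$. Over $B$ we have $F_{A+c}=F_A+F_c+\lambda^2[b\wedge c]$. Since $|b|\le C_\varepsilon r$, the bounds \eqref{eq:bounds} and \eqref{eq:alpha} give $\|[b\wedge c]\|\le C_\varepsilon\lambda$. With \eqref{eq:Fc} it follows that
\[
\bigl\|\lambda^{-2}F^+_{A+c}-(e_\varepsilon+\dd^+b)\bigr\|_{L^2(B)}\le C\varepsilon+C_\varepsilon\lambda .
\]
On $B$ we have $e_\varepsilon+\dd^+b=2\widetilde Te_\varepsilon$. This is bounded \emph{independently of $\varepsilon$}, because $K$ is smooth on $B\times B$ and $e_\varepsilon$ is bounded in $L^1$. Hence Lemma~\ref{lem:glue} shows that $\lambda^{-4}(\Sa(A+c)-1)$ differs by at most $C\varepsilon+C_\varepsilon\lambda$ from
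\begin{align*}
\|\dd b\|^2+2\int_B\bigl(|e_\varepsilon+\dd^+b|^2-|\dd^+b|^2\bigr)
&=\|\dd b\|^2+4(\dd b,e_\varepsilon)+2\|e_\varepsilon\|^2\\
&=2\|e_\varepsilon\|^2-4\|\Pi e_\varepsilon\|^2\\
&=4(Te_\varepsilon,e_\varepsilon).
\end{align*}

$\bullet$ \emph{Identifying the mass.} Since $e_\varepsilon\to e$ in $L^1$,
\[
\lim_{\varepsilon\to0}(Te_\varepsilon,e_\varepsilon)=\iint_{B\times B}\langle e(z),K(z,z')e(z')\rangle\,\dd z\,\dd z' .
\]
The form $\phi\beta$ is integrable. Stokes' theorem on $\{r\geq t\}$ for $t\to0$, together with \eqref{eq:flux}, gives its derivative in the sense of distributions:
\[
\dd^+(\phi\beta)=e+\pi^2\mu\,\delta_x .
\]
By Lemma~\ref{lem:kernel}(2) we thus have $\int_BK(z,z')e(z')\,\dd z'=-\pi^2K(z,\tilde x)\mu$ for all $z\in B$. The kernel is symmetric, so we may use this identity in both variables. The double integral equals $\pi^4m_\theta(\mu)$. Choosing first $\varepsilon$ and then $\lambda$ small finishes the proof.
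\end{proof}

\section{Ground states}

\subsection{Existence}

\begin{theorem}[Existence of ground states]\label{thm:main}
Let $M$ be a closed connected non-orientable four-manifold with any Riemannian metric. Let $\G\to M$ be an LGB with compact fibres and simple Lie algebra $\g$, equipped with a multiplicative Yang-Mills connection. Let $\PP$ be a principal $\G$-bundle and $V=\ad(\PP)$. If $\PP$ has no ground state, then:
\begin{enumerate}
\item $V'$ is flat and $V$ is not;
\item $E(V)=1$;
\item for every flat connection $\theta$ on $V'$, all dipoles have non-negative mass, and
\[
\tfrac12\chi(M)\dim\g+h^1(\theta)-h^0(\theta)\geq0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:reduction}, $E(V)$ is not attained. In particular $V$ is not flat. Proposition~\ref{prop:direct} gives a smooth connection $A_\infty$ on $V'$ with $\Sa(A_\infty)+1\le E(V)$. If $A_\infty$ were not flat, Proposition~\ref{prop:attract} and $V''\cong V$ would give $E(V)<\Sa(A_\infty)+1$. So $A_\infty$ is flat and $E(V)\geq1$.

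Now apply Proposition~\ref{prop:expansion} to any flat connection on $W=V'$. It shows that $E(V)=1$ and that no dipole has negative mass. The inequality in (3) then follows from Theorem~\ref{thm:mass}.
\end{proof}

Field redefinitions replace $\nabla^\G$ by $\nabla^\G+\ad_\xi$ for an arbitrary 1-form $\xi$ \cite[\S4.2]{Fischer}. For simple $\g$ they reach every connection. So $\nabla^\G$ can be flattened over an open set exactly when the LAB of $\G$ is flat there.

\begin{corollary}[Theories which cannot be flattened]\label{cor:curved}
Let $x\in M$. If $\ad(\PP)$ is not flat over $M\setminus\{x\}$, then $\PP$ has a ground state for every metric. If $\G$ has simply connected fibres and $\nabla^\G$ cannot be flattened over $M\setminus\{x\}$, this holds for every principal $\G$-bundle.
\end{corollary}

\begin{proof}
Twins are isomorphic over $M\setminus\{x\}$, so the first hypothesis contradicts Theorem~\ref{thm:main}(1). In the second case the fibres of $\PP$ are 2-connected, and $M\setminus\{x\}$ has the homotopy type of a 3-complex. So $\PP$ has a section there, which identifies $\ad(\PP)$ with the LAB of $\G$.
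\end{proof}

\begin{corollary}[Classical theories]\label{cor:classical}
Assume $\chi(M)+2b_1(M)<2$, and let $G$ be a compact simply connected Lie group. Then every principal $G$-bundle over $M$ has a ground state for every metric. If $G$ is simple, its action is less than $1$.
\end{corollary}

\begin{proof}
The bundle and the action split according to the simple factors of $G$, so let $G$ be simple. The bundle is trivial outside a ball. Hence $V$ is trivial, in which case there is nothing to prove, or $V'$ is trivial. The trivial connection has $h^0=\dim\g$ and $h^1=b_1(M)\dim\g$. Its total mass is $\frac12(\chi(M)+2b_1(M)-2)\dim\g<0$. So $E(V)<1$ by Theorem~\ref{thm:mass} and Proposition~\ref{prop:expansion}, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Examples}

\begin{example}[From half of the bundles to all but one]
Let $X$ be a closed simply connected four-manifold with $b_2(X)=n$. Let $M$ be its connected sum with the non-orientable $\Sph^3$-bundle over $\Sph^1$. Then $H^2(M;\Z)\cong\Z^n$ surjects onto $H^2(M;\Z_2)$, and $H^4(M;\Z)\cong\Z_2$.

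Each of the $2^n$ classes $w_2$ belongs to exactly two $\mathrm{SO}(3)$-bundles. They are the adjoint bundles of the two $\mathrm{U}(2)$-bundles with a fixed $c_1$ lifting $w_2$. They are distinct, because otherwise these $\mathrm{U}(2)$-bundles would differ by a line bundle with trivial square, and $H^2(M;\Z)$ has no torsion.

The direct method alone gives a ground state on one bundle of each pair. If $w_2\neq0$, then $w_2$ is non-zero on some 2-sphere mapped into $M\setminus\{x\}$, so the bundle is not flat there. By Corollary~\ref{cor:curved}, for every metric all $2^{n+1}$ bundles have ground states, except possibly the twin of the trivial one.
\end{example}

\begin{example}[Solutions with less action than an instanton]
Let $X$ be any closed connected oriented four-manifold, and let $M$ be its connected sum with $n\geq1$ copies of $\RP^2\times\RP^2$. Then $\chi(M)+2b_1(M)=\chi(X)+2b_1(X)-n$. So Corollary~\ref{cor:classical} applies for large $n$, and for $X=\Sph^4$ it applies to $M=\RP^2\times\RP^2$.

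The non-trivial $\mathrm{SU}(2)$-bundle over $M$ is not flat. Indeed, a flat bundle is a connected sum of flat bundles over the summands. Over $X$ these have $c_2=0$. Over $\RP^2\times\RP^2$ their holonomy is central, given by a class $a\in H^1(\RP^2\times\RP^2;\Z_2)$, and $c_2=a^4=0$.

For every metric we thus obtain a Yang-Mills connection with $0<\Sa<1$. Its pullback to $\tM$ lives on the trivial bundle, has action less than $2$, and is neither self-dual nor anti-self-dual.
\end{example}

\begin{example}[A bundle without ground state]\label{ex:RP4}
Let $M=\RP^4$ be round and $\g=\mathrm{Im}\,\mathbb{H}$. Let $W$ be the flat LAB with holonomy $\Ad_i$, and put $V=W'$. The total mass of $W$ is $\frac32-1>0$. We claim that $V$ has no ground state.

$\bullet$ $V$ is not flat. The only flat LABs are $W$ and the trivial one, and $w_2(V)=w_2(W)\neq0$. So it suffices to exclude $V\cong W$. Write $\RP^4$ as a disc with antipodal boundary points identified, and reglue in its interior. An isomorphism would restrict on the boundary to a map $\Sph^3\to\mathrm{SO}(3)$ whose lift $v\colon\Sph^3\to\Sph^3$ has degree $\pm1$ and satisfies $v(-z)=\pm\,i\,v(z)\,i^{-1}$. For either sign, the involution $q\mapsto\pm iqi^{-1}$ has a fixed point $q_0$. As the antipodal map acts freely, an equivariant perturbation makes $q_0$ a regular value. Its preimage is antipodally symmetric, so the degree is even, a contradiction.

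$\bullet$ A ground state would therefore have $0<\Sa\le1$. Its pullback to $\Sph^4$ would be a Yang-Mills connection with $0<\|F^+\|^2=\|F^-\|^2\le1$. We use the sharp gap theorem \cite[Thm.~1.1]{GKS}. For an $\mathfrak{su}(2)$ Yang-Mills connection over the round $\Sph^4$ with $F^+\not\equiv0$, it gives $\|F^+\|^2\geq1$. In the case of equality, $F^+$ is parallel for a Yamabe metric in the conformal class, which is again round.

The anti-self-dual part of the round curvature acts trivially on $\Lambda^+$. So the Ricci identity for the parallel form $F^+$ says that the components of $F^-$ commute with those of $F^+$. The components of $F^+$ do not commute with each other, since in the Weitzenb\"ock formula their brackets must balance the positive scalar curvature. They thus generate $\mathfrak{su}(2)$, and $F^-=0$. This is a contradiction.
\end{example}

\section{Future prospects}

\subsection{The exceptional bundles}

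Suppose that $V'$ is flat, that $V$ is not, and that the mass is nowhere negative. Small instantons then give no information at order $\lambda^4$, and we do not know a criterion for $E(V)$ to be attained. The first case to study is that of total mass zero. There Theorem~\ref{thm:main} gives a ground state unless the mass vanishes identically, and one may hope for a rigidity statement as in the positive mass theorem.

\subsection{Variable fibre metrics}

The Lagrangian of \cite{Fischer} also admits the fibre metrics $f\kappa$ for positive functions $f$, which we have not treated. They change the problem completely. Take the round $\Sph^4\subset\R^5$ and $f=1+\varepsilon x_5$ with $0<\varepsilon<1$. The gradient $X$ of $x_5$ is a conformal vector field. Varying a critical point along the flow of $X$ therefore gives
\[
0=\int_{\Sph^4}X(f)\,|F|^2=\varepsilon\int_{\Sph^4}|X|^2|F|^2 ,
\]
so every critical point is flat. With this fibre metric the Hopf example of \cite{Fischer} has no classical solution at all. It would be interesting to know which functions $f$ admit one.

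\renewcommand\refname{List of References}
\begin{thebibliography}{99}

\bibitem{KS} A.~Kotov and T.~Strobl. Curving Yang-Mills-Higgs gauge theories. \emph{Phys. Rev. D}, 92:085032, 2015.

\bibitem{Fischer} S.-R. Fischer. Integrating curved Yang-Mills gauge theories. arXiv preprint, 2022. Section numbers refer to the revised version.

\bibitem{Sedlacek} S.~Sedlacek. A direct method for minimizing the Yang-Mills functional over 4-manifolds. \emph{Comm. Math. Phys.}, 86:515--527, 1982.

\bibitem{BvB} P.~J. Braam and P.~van Baal. Nahm's transformation for instantons. \emph{Comm. Math. Phys.}, 122:267--280, 1989.

\bibitem{Taubes82} C.~H. Taubes. Self-dual Yang-Mills connections on non-self-dual 4-manifolds. \emph{J. Differential Geom.}, 17:139--170, 1982.

\bibitem{Taubes84b} C.~H. Taubes. Self-dual connections on 4-manifolds with indefinite intersection matrix. \emph{J. Differential Geom.}, 19:517--560, 1984.

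\bibitem{Yin} H.~Yin. Direct minimizing method for Yang-Mills energy over $SO(3)$ bundle. arXiv:2109.09311, 2021.

\bibitem{Taubes84a} C.~H. Taubes. Path-connected Yang-Mills moduli spaces. \emph{J. Differential Geom.}, 19:337--392, 1984.

\bibitem{IM} T.~Isobe and A.~Marini. On topologically distinct solutions of the Dirichlet problem for Yang-Mills connections. \emph{Calc. Var. Partial Differential Equations}, 5:345--358, 1997.

\bibitem{MR} L.~Martinazzi and T.~Rivi\`ere. Gluing instantons \`a la Brezis-Coron in dimension four and the dipole construction. \emph{C. R. Math.}, 363:1219--1261, 2025.

\bibitem{TY} Y.~Tachikawa and K.~Yonekura. Gauge interactions and topological phases of matter. arXiv:1604.06184, 2016.

\bibitem{Schoen} R.~Schoen. Conformal deformation of a Riemannian metric to constant scalar curvature. \emph{J. Differential Geom.}, 20:479--495, 1984.

\bibitem{Donaldson} S.~K. Donaldson. Connections, cohomology and the intersection forms of 4-manifolds. \emph{J. Differential Geom.}, 24:275--341, 1986.

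\bibitem{MS} H.~P. McKean and I.~M. Singer. Curvature and the eigenvalues of the Laplacian. \emph{J. Differential Geom.}, 1:43--69, 1967.

\bibitem{AB} M.~F. Atiyah and R.~Bott. A Lefschetz fixed point formula for elliptic complexes: I. \emph{Ann. of Math.}, 86:374--407, 1967.

\bibitem{AHS} M.~F. Atiyah, N.~J. Hitchin, and I.~M. Singer. Self-duality in four-dimensional Riemannian geometry. \emph{Proc. Roy. Soc. London Ser. A}, 362:425--461, 1978.

\bibitem{DK} S.~K. Donaldson and P.~B. Kronheimer. \emph{The Geometry of Four-Manifolds}. Oxford University Press, 1990.

\bibitem{Struwe} M.~Struwe. The Yang-Mills flow in four dimensions. \emph{Calc. Var. Partial Differential Equations}, 2:123--150, 1994.

\bibitem{WaldronLong} A.~Waldron. Long-time existence for Yang-Mills flow. \emph{Invent. Math.}, 217:1069--1147, 2019. arXiv:1610.03424.

\bibitem{WaldronComp} A.~Waldron. Uhlenbeck compactness for Yang-Mills flow in higher dimensions. \emph{Calc. Var. Partial Differential Equations}, 62, 2023. arXiv:1812.10863.

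\bibitem{Uhlenbeck} K.~K. Uhlenbeck. Removable singularities in Yang-Mills fields. \emph{Comm. Math. Phys.}, 83:11--29, 1982.

\bibitem{GKS} M.~Gursky, C.~L. Kelleher, and J.~Streets. A conformally invariant gap theorem in Yang-Mills theory. \emph{Comm. Math. Phys.}, 361:1155--1167, 2018.

\end{thebibliography}

\end{document}
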